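# Compensated compactness without the constant rank condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterise weak lower semicontinuity and Young measures in $L^p$ under an arbitrary homogeneous linear differential constraint, with no assumption on the rank of its symbol. It suffices to test integrands on exact smooth solutions. For $p\ge2$ the criterion is Jensen's inequality for stationary random solutions. The classical periodic condition, $\mathcal A$-quasiconvexity, is not sufficient in general, but we prove that it is sufficient for a large class of operators of non-constant rank. We also show that in three dimensions the algebraic conditions of Murat and Tartar characterise the weakly continuous polynomials for every operator.

## 1. Introduction

Let $\mathcal A=\sum_{|\alpha|=m}A_\alpha\partial^\alpha$, $m\ge1$, have constant real matrix coefficients and act on maps $\mathbb R^d\to\mathbb R^N$. Its symbol is $\mathbb A(\xi)=\sum A_\alpha\xi^\alpha$. Fix $1<p<\infty$, let $\Omega$ be a bounded open set, and put $Q=(0,1)^d$. The basic problem of compensated compactness is to describe the limits of $f(u_n)$ when
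$$u_n\rightharpoonup u\ \text{ in }L^p(\Omega),\qquad \mathcal Au_n\to\mathcal Au\ \text{ in }W^{-m,p}_{\rm loc}(\Omega).\tag{1}$$

### Known results

For quadratic $f$, Tartar [T1] solved the problem for all operators. H-measures [T2, G], H-distributions [AM] and the one-scale H-distributions of Antonić and Erceg [AE] extend this bilinear theory to variable coefficients, to $L^p$, and to problems with a characteristic length.

The general nonlinear theory assumes that $\operatorname{rank}\mathbb A(\xi)$ is constant for $\xi\neq0$. Under this hypothesis, Murat [Mu] characterised the weakly continuous functions. Fonseca and Müller [FM], following Morrey, Dacorogna [D] and Kinderlehrer–Pedregal [KP], characterised lower semicontinuity and Young measures by *$\mathcal A$-quasiconvexity*. This is the inequality $\int_Qf(z+w)\ge f(z)$ for all $z$ and all smooth $\mathbb Z^d$-periodic $w$ with mean zero and $\mathcal Aw=0$.

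These proofs project approximate solutions onto exact ones, and the required estimate holds only for constant rank operators [GR1]. Beyond constant rank, Müller [Mü] and Lee–Müller–Müller [LMM] proved Tartar's conjecture on separately convex functions, and Harris–Kirchheim–Lin [HKL] treated triangular matrices. Further partial results are in [HNR, CR]. The general problem is discussed as open in [GR1, GR2, CR].

### New results

Let $\mathcal C_p$ be the set of continuous $f:\mathbb R^N\to\mathbb R$ with $0\le f\le C(1+|\cdot|^p)$. A *test field* is a random element $W$ of $C^\infty(\mathbb R^d;\mathbb R^N)$ whose law is invariant and ergodic under translations, with
$$\mathcal AW=0,\qquad \mathbf E|W(0)|^p<\infty,\qquad \mathbf EW(0)=0.$$
Consider three properties of $f\in\mathcal C_p$.

* **(L)** For every $\Omega$, (1) implies $\liminf\int_\Omega f(u_n)\ge\int_\Omega f(u)$.
* **(E)** $\liminf\int_Qf(z+w_n)\ge f(z)$ whenever $z\in\mathbb R^N$, $w_n\in C^\infty(\mathbb R^d)$, $\mathcal Aw_n=0$ and $w_n\rightharpoonup0$ in $L^p(Q)$.
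* **(S)** $\mathbf Ef(z+W(0))\ge f(z)$ for every $z\in\mathbb R^N$ and every test field $W$.

**Theorem 1.** *For every $\mathcal A$ and $1<p<\infty$, (L) and (E) are equivalent and imply (S). For $p\ge2$ all three are equivalent.*

For example, the solutions of $\partial_jw_i=0$ $(i\ne j)$ are $w_i=w_i(x_i)$. Separately convex functions therefore satisfy (E) by Fubini's theorem, and we recover the semicontinuity theorem of [LMM].

The next theorem is a nonlinear counterpart of the localisation principle for H-distributions, together with its converse. Let $\mathcal Lu=\sum_{|\alpha|=m}\partial^\alpha(A_\alpha u)$ with $A_\alpha\in C(\overline\Omega)$, and let $\mathcal A_x$ be the operator with coefficients frozen at $x$. Write $\bar\nu$ for the barycentre of $\nu$.

**Theorem 2.** *Let $(\nu_x)_{x\in\Omega}$ be a measurable family of probability measures with $\int_\Omega\langle\nu_x,|\cdot|^p\rangle dx<\infty$. The following are equivalent.*

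1. *It is the Young measure of a sequence with $u_n\rightharpoonup u$ in $L^p(\Omega)$ and $\mathcal Lu_n\to\mathcal Lu$ in $W^{-m,p}_{\rm loc}(\Omega)$.*
2. *For a.e. $x$, $\langle\nu_x,f\rangle\ge f(\bar\nu_x)$ for all $f\in\mathcal C_p$ that satisfy (E) for $\mathcal A_x$.*

*For $p\ge2$, (E) may be replaced by (S).*

An *arrangement* is a finite family $\mathcal H$ of linear subspaces that contains $\{0\}$ and $\mathbb R^d$ and is closed under intersection. For $H\in\mathcal H$, let $H^\circ$ be $H$ minus the members of $\mathcal H$ strictly contained in $H$. We call $\mathcal A$ *adapted* to $\mathcal H$ if $\operatorname{rank}\mathbb A$ is constant on each $H^\circ$. Constant rank is the case $\mathcal H=\{\{0\},\mathbb R^d\}$.

**Theorem 3.** *(a) There are a first order operator on $\mathbb R^2$ and a nonnegative quartic polynomial that satisfies Jensen's inequality for smooth solutions periodic with respect to any lattice, but violates (L) for $p=4$.*

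*(b) If $p\ge2$ and $\mathcal A$ is adapted to the arrangement of coordinate subspaces, then $f\in\mathcal C_p$ satisfies (L) if and only if it is $\mathcal A$-quasiconvex.*

Part (b) covers all constant rank operators, those of [Mü, LMM], and every system that controls a chosen set of partial derivatives $\partial^\alpha u_i$ of order $m$.

**Theorem 4.** *Suppose that $d\le3$ and $\mathcal A$ is arbitrary, or that $\mathcal A$ is adapted to some arrangement. Let $f$ be a polynomial with $2\le\deg f<p$. Then (1) implies $f(u_n)\rightharpoonup f(u)$ in $L^1$ if and only if*
$$D^rf(z)[\lambda_1,\dots,\lambda_r]=0\tag{MT}$$
*for all $z$, all $r\ge2$, all linearly dependent nonzero $\xi_1,\dots,\xi_r$, and all $\lambda_i\in\ker\mathbb A(\xi_i)$.*

Necessity of (MT) is classical [T1, Mu]. For sufficiency, $d=3$ is the first dimension that does not reduce to the quadratic theorem.

We do not settle whether (S) implies (L) for $p<2$, whether finite sums of plane waves suffice as test fields, or whether Theorem 4 holds for all operators when $d\ge4$.

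### Method

We do not approximate $u_n$ by exact solutions. Instead, we write the Jensen gap as a sum over scales, using the Poisson martingale (cf. [GV]; Haar martingales play a related role in [Mü, LMM]). Suppose a block of scales contributes negatively compared with its own energy, which may be very small. Adding independent copies, as in the construction of infinitely divisible laws, amplifies this defect to a fixed size. On a bounded range of scales, compactness then produces exact solutions that violate (E) or (S).

## 2. Preliminaries

### 2.1. Regular integrands

Put $\langle z\rangle=(1+|z|^2)^{1/2}$ and $\psi(z)=\langle z\rangle^p-1$. The function $\psi$ is convex and radial, and
$$\psi(w)\asymp|w|^2\langle w\rangle^{p-2},\qquad \psi(w+y)\le C(\psi(w)+\psi(y)),\qquad D^2\psi(z)\asymp\langle z\rangle^{p-2}I.$$
For smooth $g$ write
$$R_g(z,w)=g(z+w)-g(z)-Dg(z)w=\int_0^1(1-s)D^2g(z+sw)[w,w]\,ds.$$
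Since $\psi(w)=R_\psi(0,w)$ and $|p-2|\le p$, Peetre's inequality gives the first part of
$$C^{-1}\langle z\rangle^{-p}\psi(w)\le R_\psi(z,w)\le C\langle z\rangle^p\psi(w);\qquad \psi(w)\le CR_\psi(z,w)\ \text{ if }p\ge2.\tag{2}$$
For the second part, note that $|z+sw|\ge|w|/8$ outside an $s$-interval of length $1/4$.

Call $g\ge0$ *regular* if $g=c+h$ with $c$ smooth and convex, $h\in C_c^\infty$, and $|D^2g|+|D^3g|\le C\langle\cdot\rangle^{p-2}$.

Properties (E) and (S) are preserved by taking the maximum with a convex function of $p$-growth. They are also preserved by mollification, by Fatou's lemma and Fubini's theorem respectively. If $f\le\frac12C_0(1+\psi)$ and $\rho_\delta$ is a standard mollifier, then $g=\rho_\delta*\max(f,C_0\psi-L)$ is regular. As $\delta\to0$ and then $L\to\infty$, these functions converge to $f$ with a uniform $p$-growth bound. Hence, to prove Jensen's inequality for a measure with finite $p$-th moment, it suffices to treat regular integrands.

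Fix a regular $g$ and write $R=R_g$. Constants may depend on $g$. We have $|R|+|D_zR|\le CR_\psi$. For $|z|\le M$ and $\varepsilon>0$,
$$|R(z+y,w)-R(z,w)|\le C_M\min(1,|y|)\big(R_\psi(z+y,w)+\psi(w)\big),\tag{3}$$
$$|R(z,w+y)-R(z,w)|\le\varepsilon\psi(w)+C_{M,\varepsilon}\psi(y).\tag{4}$$
For (3), use the bound on $D_zR$ if $|y|\le1$. For (4), use $|D_wR(z,w)|\le C_M\psi(w)/|w|$ if $|y|/|w|$ is small. In the remaining cases, estimate the two terms separately.

### 2.2. Two probabilistic lemmas

**Lemma 5 (amplification).** *(a) Independent centred random vectors satisfy*
$$\mathbf E\psi\Big(\sum\zeta_i\Big)\le\exp\Big(C\sum\mathbf E\psi(\zeta_i)\Big)-1.$$

*(b) Given $M,\varepsilon>0$, there are $\theta,\kappa,C_*>0$ with the following property. Let $|z|\le M$ and $\mathcal E>0$, and let $\zeta$ be centred with*
$$\mathbf E\psi(\zeta)\le2\mathcal E,\qquad \mathbf ER(z,\zeta)\le-\varepsilon\mathcal E/2.$$
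*Put $J=\lceil\theta/\mathcal E\rceil$. Then $J\mathcal E\le C_*$, and independent copies of $\zeta$ satisfy*
$$\mathbf Eg(z+\zeta_1+\dots+\zeta_J)\le g(z)-\kappa.$$

*Proof.* Let $S_i=\zeta_1+\dots+\zeta_i$. By independence and (2),
$$1+\mathbf E\psi(S_i)=1+\mathbf E\psi(S_{i-1})+\mathbf ER_\psi(S_{i-1},\zeta_i)\le(1+\mathbf E\psi(S_{i-1}))(1+C\mathbf E\psi(\zeta_i)).$$
This proves (a).

For (b), take $\theta\le1$. For $i\le J$ we have $(i-1)\mathcal E<\theta$, so $\mathbf E\psi(S_{i-1})\le C\theta$. By (2), the right side of (3) is at most $C_M(\psi(y)^{1/2}+\psi(y))\psi(w)$. Therefore, for small $\theta$,
$$\mathbf Eg(z+S_J)-g(z)=\sum_{i\le J}\mathbf ER(z+S_{i-1},\zeta_i)\le J\mathcal E\big(-\varepsilon/2+C_M\sqrt\theta\big)\le-\varepsilon\theta/4.$$
Finally, $\varepsilon\mathcal E/2\le g(z)-\mathbf Eg(z+\zeta)\le C_M$ and $J\mathcal E\le\theta+\mathcal E$. ∎

**Lemma 6.** *Let $f$ satisfy (E). Let $S^k$ be random smooth solutions on $\mathbb R^d$ with $\sup_k\mathbf E\int_Q|S^k|^p<\infty$. Suppose $\int\phi S^k\to0$ in probability for every $\phi\in C_c^\infty(Q)$. Then $\liminf\mathbf E\int_Qf(z+S^k)\ge f(z)$.*

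*Proof.* Given $L,\delta>0$, there are finitely many $\phi_i$ and an $\eta>0$ such that every smooth solution with $\|w\|_{L^p(Q)}\le L$ and $\max_i|\int\phi_iw|\le\eta$ satisfies $\int_Qf(z+w)\ge f(z)-\delta$. Otherwise a diagonal sequence would contradict (E). The field $S^k$ meets these conditions with probability at least $1-CL^{-p}-o(1)$. Since $f\ge0$, the claim follows. ∎

Taking $S^k=W(k\,\cdot)$ and using the mean ergodic theorem shows that **(E) implies (S)**.

### 2.3. The Poisson martingale

The Poisson kernel $P_t(x)=c_dt(t^2+|x|^2)^{-(d+1)/2}$ satisfies
$$P_s*P_t=P_{s+t},\qquad|\nabla^iP_t|\le C_it^{-i}P_t,\qquad P_{t'}\le(t'/t)P_t\quad(t'\ge t).\tag{5}$$
For $v=(v_\alpha)_{|\alpha|=m}$ let $\mathcal Bv=\sum\partial^\alpha v_\alpha$. Call $(u,v)$ an *admissible pair* if
$$\int(|u|^p+|v|^p)P_1\,dx<\infty,\qquad \mathcal Au=\mathcal Bv\ \text{ in }\mathcal D'(\mathbb R^d).$$
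This class is invariant under translations and dilations. By (5), $u_t=P_t*u$ and $v_t=P_t*v$ are smooth and satisfy $\mathcal Au_t=\mathcal Bv_t$.

Put $t_j=2^{-j}$. Let $Y_0=0$, and let the increments $Y_j-Y_{j-1}$ be independent with densities $P_{t_j}$. Denote the filtration by $(\mathcal F_j)$. For $i>j$, $Y_i-Y_j$ has density $P_{t_j-t_i}$. The limit $Y_\infty$ exists almost surely, and $Y_\infty-Y_j$ has density $P_{t_j}$. Thus
$$X_j=u_{t_j}(Y_j),\qquad Z_j=v_{t_j}(Y_j)$$
are $L^p$ martingales with terminal values $X_\infty=u(Y_\infty)$ and $Z_\infty=v(Y_\infty)$. Conditionally on $\mathcal F_j$, the process $(X_{j+i},Z_{j+i})_{i\ge0}$ is the martingale of the admissible pair $(u,v)(Y_j+t_j\,\cdot)$.

## 3. The block inequality

For a given integer $b\ge1$ write
$$D_i=\mathbf E\psi(X_{b+i}-X_b),\qquad\widetilde D_i=\mathbf E\psi(Z_{b+i}-Z_b).$$
Both are nondecreasing in $i$.

**Proposition 7.** *Let $g$ be regular and satisfy (E) or (S). For all $M,\varepsilon>0$ there is an integer $k\ge1$ with the following property. For every integer $a\ge1$ there are integers $b,K\ge1$ such that every admissible pair with $|X_0|\le M$ satisfies*
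$$\mathbf ER(X_0,X_{b+a}-X_b)\ge-\varepsilon\big(D_{a+1}+kD_k+K\widetilde D_a\big).\tag{6}$$
*Under (E) one can take $b=1$.*

It is essential that $k$ does not depend on the block length $a$.

*Proof.* Suppose not. Then for each $k$ there is $a=a(k)$ such that, for every $K$, some pair violates (6), with $b=1$ in case (E) and $b=K$ in case (S). For this pair let $z=X_0$, and let $\mathcal E>0$ be the bracket in (6). Define the smooth random field
$$W(x)=u_{t_{b+a}}(Y_{b+a}+t_bx)-u_{t_b}(Y_b+t_bx),$$
and define $\widetilde W$ in the same way from $v$. Both fields and all their derivatives are centred at every point. Moreover,
$$\mathcal AW=\mathcal B\widetilde W,\qquad \mathbf E\psi(W(0))\le\mathcal E,\qquad\mathbf ER(z,W(0))<-\varepsilon\mathcal E.$$

Translating $W$ by $x$ amounts to replacing $Y_b$ by $Y_b+t_bx$ while keeping $Y_{b+a}-Y_b$ fixed. The density of $Y_b$ is $P_{1-t_b}$, and $1-t_b\ge1/2$. By (5), every measurable functional $G\ge0$ satisfies
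$$e^{-Ct_b|x|}\mathbf EG(W)\le\mathbf EG(W(x+\cdot))\le e^{Ct_b|x|}\mathbf EG(W),\tag{7}$$
$$\int P_1(x)\,\mathbf EG(W(x+\cdot))\,dx\le2\,\mathbf EG(W).\tag{8}$$
The same holds for $\widetilde W$.

*Step 1: amplification.* We have $\mathbf E|R(z,W(0))|\le C_M\mathcal E$. By (7), there is $r=r(M,\varepsilon)>0$ such that $\zeta=W(x)$ satisfies the hypotheses of Lemma 5(b) for all $x\in r\overline Q$. Let $(S,\widetilde S)$ be the sum of $J=\lceil\theta/\mathcal E\rceil$ independent copies of $(W,\widetilde W)$. Then $J\mathcal E\le C_*$ and
$$\mathbf Eg(z+S(x))\le g(z)-\kappa,\qquad\mathbf E\psi(S(x))\le C\qquad(x\in r\overline Q).\tag{9}$$
These constants are independent of $k$ and $K$.

*Step 2: $S$ is weakly small.* Fix $\phi\in C_c^\infty(\mathbb R^d)$ and put $s=2^{-k}$. We have $|\phi-P_s*\phi|\le\eta_kP_1$ with $\eta_k\to0$. Indeed, $P_s*\phi\to\phi$ uniformly, and $|P_s*\phi|\le Cs|x|^{-d-1}$ for large $|x|$. Split
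$$\int\phi W=\int(\phi-P_s*\phi)W+\int\phi\,(P_s*W).$$
For large $k$, Jensen's inequality and (8) give
$$\mathbf E\psi\Big(\int\phi W\Big)\le C\eta_k\mathcal E+C_\phi\,\mathbf E\psi\big((P_s*W)(0)\big).$$
Let $H=u_{t_{b+k}}(Y_\infty)-X_b$. The semigroup property gives
$$(P_s*W)(0)=\mathbf E[H\mid\mathcal F_{b+a}]-\mathbf E[H\mid\mathcal F_b].$$
Since $P_{t_b}\le2P_{t_b-t_{b+k}}$, we have $\mathbf E\psi(H)\le2D_k\le2\mathcal E/k$. Hence $\mathbf E\psi(\int\phi W)\le C_\phi(\eta_k+1/k)\mathcal E$. By Lemma 5(a),
$$\sup_K\mathbf E\psi\Big(\int\phi S\Big)\to0\qquad(k\to\infty).\tag{10}$$

*Step 3: the limit $K\to\infty$, with $k$ fixed.* For a multi-index $\beta\ne0$,
$$\partial^\beta u_{t_j}(Y_j)=\int\partial^\beta P_{t_{j+1}}(Y_j-y)\,\big(u_{t_{j+1}}(y)-X_j\big)\,dy.$$
By (5), it follows that
$$t_j^{|\beta|}|\partial^\beta u_{t_j}(Y_j)|\le C_\beta\,\mathbf E\big[|X_{j+1}-X_j|\bigm|\mathcal F_j\big].$$
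Taking $j=b$ and $j=b+a$ gives $\mathbf E\psi(\partial^\beta W(0))\le C_{\beta,a}D_{a+1}\le C_{\beta,a}\mathcal E$.

By (7) and Lemma 5(a), for every $\beta$ the quantity $\mathbf E|\partial^\beta S(x)|$ is bounded, uniformly in $K$ and locally uniformly in $x$. By Sobolev embedding, the laws of $S$ are tight in $C^\infty(\mathbb R^d)$. Along a subsequence, $S$ converges in law to a field $S^k$, and $z\to z_k$.

We also have $\mathbf E\psi(\widetilde W(0))\le\mathcal E/K$, so $\mathbf E|\widetilde S(x)|\to0$ locally uniformly. Since $\mathcal AS=\mathcal B\widetilde S$, it follows that $\mathcal AS^k=0$ almost surely. The bounds (9) and (10) pass to $(z_k,S^k)$ because $g$ and $\psi$ are nonnegative and continuous. Passing to a subsequence in $k$, assume $z_k\to z_*$.

*Step 4: case (E).* Lemma 6 applies to the solutions $S^k(r\,\cdot)+z_k-z_*$, with base point $z_*$. It contradicts (9).

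*Step 5: case (S).* We first show that $S^k$ is stationary. Let $\ell(W)=\sum_i\lambda_i\cdot W(x_i)$ be a finite sum, and put $\omega(t)=e^{it}-1-it$. Since $|\omega(t)|\le2\min(t^2,|t|)$, we have $\mathbf E|\omega(\ell(W))|\le C_\ell\mathcal E$. Centring and (7) give
$$\big|\mathbf Ee^{i\ell(W(x+\cdot))}-\mathbf Ee^{i\ell(W)}\big|=\big|\mathbf E\omega(\ell(W(x+\cdot)))-\mathbf E\omega(\ell(W))\big|\le C_{\ell,x}t_b\mathcal E.$$
The corresponding difference for $S$ is at most $J$ times as large. It is therefore $O(2^{-K})$, which proves stationarity.

Let $\bar S^k$ be the conditional expectation of $S^k(0)$ given the translation invariant events. If $\int\phi=1$, it is also the conditional expectation of $\int\phi S^k$. Thus $\bar S^k\to0$ in probability, by (10). On almost every ergodic component, $S^k-\bar S^k$ is a test field. Hence (S) gives
$$\mathbf Eg(z_k+S^k(0))\ge\mathbf Eg(z_k+\bar S^k).$$
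The lower limit of the right side is at least $g(z_*)$. This contradicts (9). ∎

## 4. Summation over scales

For $1<q<\infty$, call $(w_n)$ *$q$-null* if the supports lie in a fixed bounded set, $w_n\rightharpoonup0$ in $L^q(\mathbb R^d)$, and $\mathcal Aw_n\to0$ in $W^{-m,q}(\mathbb R^d)$.

Let $T=(T_\alpha)_{|\alpha|=m}$ be the Fourier multiplier with symbols $\frac{m!}{\alpha!}\xi^\alpha\mathbb A(\xi)|\xi|^{-2m}$. It is bounded on every such $L^q$, and $\mathcal A=\mathcal BT$. Given the first two conditions above, the third is equivalent to $Tw_n\to0$ in $L^q$. Indeed, the low frequencies of $w_n$ converge strongly to zero, and at high frequencies $T$ is a multiplier of order $-m$ composed with $\mathcal A$.

Let $\mathcal Y=\mathcal Y(\mathcal A)$ be the set of probability measures $\nu$ that are generated on $Q$, as homogeneous Young measures, by $\bar\nu+w_n$, where $(w_n)$ is $p$-null, $w_n$ vanishes outside $Q$, and $(|w_n|^p)$ is equi-integrable.

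**Proposition 8.** *Suppose $f\in\mathcal C_p$ satisfies (E), or $p\ge2$ and $f$ satisfies (S). Then $\langle\nu,f\rangle\ge f(\bar\nu)$ for all $\nu\in\mathcal Y$.*

*Proof.* By §2.1 we may replace $f$ by a regular $g=c+h$. Put $z=\bar\nu$, and consider the martingales of the admissible pairs $(z+w_n,Tw_n)$. We suppress the index $n$, and $o(1)$ refers to $n\to\infty$.

The variables $\psi(X_\infty)$ are uniformly integrable, and $\mathbf E\psi(Z_\infty)\to0$. For fixed $t$, $P_t*w_n\to0$ pointwise and boundedly, so $\mathbf Eg(X_j)\to g(z)$ for fixed $j$. Also,
$$\mathbf Eg(X_\infty)-g(z)\to\Delta:=\big(\langle\nu,g\rangle-g(z)\big)\int_QP_1.$$
We must show that $\Delta\ge0$.

Fix $M,\varepsilon>0$. Take $k$ from Proposition 7, any $a\ge k^2$, and the corresponding $b$ and $K$. Let $\tau$ be the first $j$ with $|X_j|>M$ or $|Z_j|>1$. Doob's inequality gives $\mathbf P(\tau<\infty)\le C/M+o(1)$.

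*Step 1: energy.* Put
$$\gamma_i=\mathbf E[\psi(X_{i+1})-\psi(X_i)\mid\mathcal F_i]\ge0,\qquad\Gamma=\sum_{i\ge0}\gamma_i.$$
Then $\mathbf E\Gamma\le\mathbf E\psi(X_\infty)\le C$ and
$$\mathbf E[R_\psi(X_j,X_{j+i}-X_j)\mid\mathcal F_j]=\mathbf E[\gamma_j+\dots+\gamma_{j+i-1}\mid\mathcal F_j].\tag{11}$$
Consequently, for $i\ge1$,
$$\sum_{j\ge0}\mathbf E\big[1_{\tau>j}\,\psi(X_{j+b+i}-X_{j+b})\big]\le C_M\,i\,\mathbf E\psi(X_\infty).\tag{12}$$
If $p\ge2$, this follows from the last bound in (2), for any $b$. If $b=1$, write the increment as $(X_{j+1+i}-X_j)-(X_{j+1}-X_j)$ and use (2) with $|X_j|\le M$. The same estimate holds with $Z$ in place of $X$.

Apply (6) conditionally on $\mathcal F_j$, on the event $\{\tau>j\}$, and sum over $j$. By (12) and $a\ge k^2$,
$$I:=\sum_{j\ge0}\mathbf E\big[1_{\tau>j}R(X_j,X_{j+b+a}-X_{j+b})\big]\ge-C_M\varepsilon a-o(1).\tag{13}$$

*Step 2: telescoping.* For fixed integers $l\ge0$ and $i\ge1$ we claim
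$$\frac1i\sum_{j\ge0}\mathbf E\big[1_{\tau>j}R(X_{j+l},X_{j+l+i}-X_{j+l})\big]\le\Delta+C/M+o(1).\tag{14}$$
The series converges absolutely by (11). Its $j$-th term equals $\mathbf E[1_{\tau>j}(g(X_{j+l+i})-g(X_{j+l}))]$. For $0\le r<i$, the terms with $j\equiv r\pmod i$ sum to $\mathbf Eg(X_\sigma)-\mathbf Eg(X_{r+l})$, where
$$\sigma=l+\inf\{j\ge\tau:j\equiv r\ (\mathrm{mod}\ i)\}.$$
This is a stopping time, and $\sigma=\infty$ on $\{\tau=\infty\}$. Convexity of $c$ and boundedness of $h$ give
$$\mathbf Eg(X_\sigma)\le\mathbf Eg(X_\infty)+2\|h\|_\infty\mathbf P(\tau<\infty).$$
Averaging over $r$ proves (14).

*Step 3: case (E).* Here $b=1$. By (4) and (12),
$$I\le\sum_{j\ge0}\mathbf E\big[1_{\tau>j}R(X_j,X_{j+a+1}-X_j)\big]+C_M\varepsilon a+C_{M,\varepsilon}.$$
Combining (13) with (14) for $l=0$, $i=a+1$ gives
$$\Delta\ge-C_M\varepsilon-C_{M,\varepsilon}/a-C/M.$$
Let $a\to\infty$, then $\varepsilon\to0$, then $M\to\infty$.

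*Step 4: case (S), $p\ge2$.* Now $b$ may be much larger than $a$. Set $X_i=X_0$ for $i<0$. After passing to a subsequence in $n$, chosen before the parameters above, the bounded limits
$$\delta(s,s')=\lim_n\sum_{i\ge0}\mathbf E\big[\gamma_i\min(1,|X_{i-s}-X_{i-s'}|)\big]$$
exist for all integers $0\le s<s'$. Use (3) and (2) to move the base point in $I$ from $X_j$ to $X_{j+b}$. The factor $\min(1,|X_{j+b}-X_j|)$ is $\mathcal F_{j+b}$-measurable, so (11) gives
$$I\le\sum_{j\ge0}\mathbf E\big[1_{\tau>j}R(X_{j+b},X_{j+b+a}-X_{j+b})\big]+C_M\sum_{s=0}^{a-1}\delta(s,s+b)+o(1).$$
Combining (13) with (14) for $l=b$, $i=a$ gives
$$\Delta\ge-C_M\varepsilon-\frac{C_M}a\sum_{s=0}^{a-1}\sup_{s'>s}\delta(s,s')-C/M.$$
We can conclude as in Step 3 once we prove
$$\sup_{s'>s}\delta(s,s')\to0\qquad(s\to\infty).\tag{15}$$

First, the variables $\Gamma$ are uniformly integrable in $n$. Indeed, stopping at the first $j$ with $\gamma_0+\dots+\gamma_j>\lambda$ gives
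$$\mathbf E(\Gamma-\lambda)^+\le\mathbf E[\psi(X_\infty)1_{\Gamma>\lambda}],$$
and $\mathbf P(\Gamma>\lambda)\le C/\lambda$.

Next, let $N_\eta$ be the largest number of non-overlapping time intervals across which $X$ changes by more than $\eta$. Consider the successive stopping times at which $X$ has moved by more than $\eta/2$ since the preceding one. Each interval $(i,i']$ counted by $N_\eta$ contains such a time. Orthogonality of martingale increments gives $\mathbf EN_\eta\le4\eta^{-2}\mathbf E|X_\infty|^2\le C\eta^{-2}$.

If (15) fails, there are $\delta_0>0$ and $s_1<s_1'<s_2<s_2'<\cdots$ with $\delta(s_l,s_l')\ge\delta_0$. Averaging over $l\le L$ yields
$$\delta_0\le\sup_n\mathbf E\big[\Gamma\,\big(\eta+\min(1,N_\eta/L)\big)\big].$$
Letting $L\to\infty$ and using uniform integrability gives $\delta_0\le C\eta$ for every $\eta>0$. This contradiction proves (15). ∎

## 5. Proofs of Theorems 1 and 2

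This section follows the localisation and duality scheme of [KP, FM], avoiding projections. Write $\mathcal Y_z=\{\nu\in\mathcal Y:\bar\nu=z\}$. This is the translate of $\mathcal Y_0$ by $z$.

By the Leibniz rule and Rellich's theorem, a $q$-null sequence remains $q$-null after multiplication by a smooth function. If $(|w_n|^q)$ is equi-integrable, the same holds for indicator functions, by approximation.

**Lemma 9.** *Let $1<q\le p$, and let $\nu$ have finite $p$-th moment.*

*(a) If $\bar\nu+w_n$ generates $\nu$ on $Q$, where $(w_n)$ is $q$-null and vanishes outside $Q$, then $\nu\in\mathcal Y$.*

*(b) If $\nu$ is a weak limit of measures in $\mathcal Y$ with bounded $q$-th moments, then $\nu\in\mathcal Y$. Each $\mathcal Y_z$ is convex.*

*(c) Condition 1 of Theorem 2 holds if and only if $\nu_x\in\mathcal Y(\mathcal A_x)$ for a.e. $x$. In that case one can choose $(|u_n|^p)$ equi-integrable, with $\mathcal L(u_n-u)\to0$ in $W^{-m,p}(\Omega)$.*

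*Proof.* (a) Let $w_n'$ be the radial truncation of $w_n$ at height $L_n$. Choose $L_n\to\infty$ so slowly that $\int|w_n'|^p\to\int|y-\bar\nu|^pd\nu(y)$. For $1<s<q$ we have $w_n-w_n'\to0$ in $L^s$. Thus $(w_n')$ is $s$-null and generates the same Young measure. Convergence of the norms makes $(|w_n'|^p)$ equi-integrable.

Split $w_n'$ into a bounded part and a part that is small in $L^p$. Since $T$ is bounded on $L^{2p}$ and on $L^p$,
$$\sup_n\int_{\{|Tw_n'|>\lambda\}}|Tw_n'|^p\to0\qquad(\lambda\to\infty).$$
The integral over the complement is at most $\lambda^{p-s}\|Tw_n'\|_s^s$, which tends to zero as $n\to\infty$. So $(w_n')$ is $p$-null.

(b) The first claim follows by applying (a) to a diagonal sequence. For convexity, let $w_n^1,w_n^2$ correspond to two measures in $\mathcal Y_z$. Choose $E_l\subset Q$ with $1_{E_l}\overset*\rightharpoonup\lambda\in[0,1]$, and take a diagonal sequence of $1_{E_l}w_n^1+1_{Q\setminus E_l}w_n^2$.

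(c) Let $\nu_x^0$ be $\nu_x$ translated to have barycentre zero. Assume condition 1, put $w_n=u_n-u$, and fix $q\in(1,p)$. Almost every $x$ has the following two properties: $\nu_x$ has finite $p$-th moment, and $x$ is a Lebesgue point of $y\mapsto\langle\nu_y^0,F\rangle$ for $F=|\cdot|^q$ and for all $F$ in a countable dense subset of $C_0(\mathbb R^N)$.

For such $x$ put $w_{n,r}=1_Qw_n(x+r\,\cdot)$. For $\phi\in C_c^\infty(Q)$, as $n\to\infty$,
$$\mathcal A_x(\phi w_{n,r})=\sum\partial^\alpha\big[(A_\alpha(x)-A_\alpha(x+r\,\cdot))\phi w_{n,r}\big]+o(1)\quad\text{in }W^{-m,q}.$$
Since $(|w_n|^q)$ is equi-integrable, we may let $\phi\uparrow1_Q$. The quantity $\lim_n\|w_{n,r}\|_q$ stays bounded as $r\to0$. Hence $\limsup_n\|\mathcal A_xw_{n,r}\|_{W^{-m,q}}\to0$ as $r\to0$. A diagonal sequence is $q$-null for $\mathcal A_x$ and generates $\nu_x^0$. Now apply (a).

Conversely, assume $\nu_x\in\mathcal Y(\mathcal A_x)$ a.e., and let $\delta>0$. Lusin's theorem gives finitely many disjoint compact sets $E_i\subset\Omega$, each contained in a translate of $Q$, and points $x_i\in E_i$ with $\nu_{x_i}\in\mathcal Y(\mathcal A_{x_i})$, such that:

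* the integral of $\langle\nu_x^0,1+|\cdot|^p\rangle$ over $\Omega\setminus\bigcup E_i$ is less than $\delta$;
* on $E_i$, both $|A_\alpha(x)-A_\alpha(x_i)|$ and the $p$-Wasserstein distance from $\nu_x^0$ to $\nu^0_{x_i}$ are less than $\delta$.

Let $w_n^i$ be the sequence defining $\nu^0_{x_i}$, translated to the cube containing $E_i$, and put $w_n=\sum1_{E_i}w_n^i$. Then $\limsup_n\|\mathcal Lw_n\|_{W^{-m,p}}\le C\delta$. As $\delta\to0$, choose a diagonal sequence that generates $(\nu_x^0)$ and satisfies $\mathcal Lw_n\to0$ and $\int|w_n|^p\to\int\langle\nu_x^0,|\cdot|^p\rangle dx$. The last property gives equi-integrability. Take $u_n(x)=\bar\nu_x+w_n(x)$. ∎

**Proof of Theorem 1.** Clearly (L) implies (E), and (E) implies (S) by §2.2. Assume (E), or assume (S) and $p\ge2$. Given (1), pass to a subsequence that realises the lower limit and generates a Young measure $(\nu_x)$. Lemma 9(c) and Proposition 8 give
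$$\liminf\int_\Omega f(u_n)\ge\int_\Omega\langle\nu_x,f\rangle\,dx\ge\int_\Omega f(u).\qquad∎$$

**Proof of Theorem 2.** By Lemma 9(c), Proposition 8 and Theorem 1, it remains to prove the following for a fixed operator $\mathcal A$. If $\nu\notin\mathcal Y$ has finite $p$-th moment, then it violates Jensen's inequality for some $f\in\mathcal C_p$ satisfying (E).

Fix $q\in(1,p)$. By Lemma 9(b), $\nu$ lies outside the closure of the convex set $\mathcal Y_{\bar\nu}$, in the topology of testing against continuous functions of $q$-growth. The Hahn–Banach theorem gives such a function $F$ with
$$\langle\nu,F\rangle<\inf_{\mu\in\mathcal Y_{\bar\nu}}\langle\mu,F\rangle.$$
After adding a small multiple of $|\cdot|^p$ and a constant, we may assume that $F\in\mathcal C_p$ and $F\ge c_0|\cdot|^p$ with $c_0>0$. Define
$$f(z)=\inf_{\mu\in\mathcal Y_z}\langle\mu,F\rangle=\inf_{\mu\in\mathcal Y_0}\langle\mu,F(z+\cdot)\rangle.$$
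The second expression shows that $f$ is upper semicontinuous. By coercivity and Lemma 9(b), $f$ is lower semicontinuous and the infimum is attained. Since $0\le f\le F$, we have $f\in\mathcal C_p$ and $\langle\nu,f\rangle<f(\bar\nu)$.

To verify (E), let $z$ and $w_n$ be as in that condition. Choose simple functions $s_n$ with
$$\|s_n-z-w_n\|_{L^p(Q)}\le1/n,\qquad\int_Qf(s_n)\le\int_Qf(z+w_n)+1/n.$$
Apply Lemma 9(c) to minimising measures at the values of $s_n$. This gives $u_n$ with
$$\int_QF(u_n)\le\int_Qf(s_n)+1/n,\qquad\|u_n-s_n\|_{W^{-1,p}}+\|\mathcal A(u_n-s_n)\|_{W^{-m,p}}\le1/n.$$
By coercivity, $(u_n)$ satisfies (1) with limit $z$. By Lemma 9(c), the Young measures of its subsequences lie in $\mathcal Y_z$ a.e. Therefore
$$\liminf\int_Qf(z+w_n)\ge\liminf\int_QF(u_n)\ge f(z).\qquad∎$$

## 6. Proof of Theorem 3

### 6.1. The counterexample

The example uses cubic resonances, as in [T1, Š]. Let $t_1,\dots,t_6$ be algebraically independent real numbers. For $u=(u_{ab})_{1\le a<b\le6}$ define
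$$(\mathcal Au)_{ab}=\partial_2u_{ab}-(t_a+t_b)\partial_1u_{ab},$$
$$f(z)=C_0+\sum_{a<b}(z_{ab}^2+z_{ab}^4)-3\sum_{a<b<c}z_{ab}z_{bc}z_{ac},$$
with $C_0$ so large that $f\ge0$.

Let $w$ be a smooth solution of mean zero that is periodic with respect to some lattice. If $w_{ab}\not\equiv0$, the line of slope $t_a+t_b$ contains a nonzero vector of the dual lattice. The slopes $l_1,\dots,l_4$ of four such lines would have rational cross-ratio
$$\frac{(l_1-l_3)(l_2-l_4)}{(l_1-l_4)(l_2-l_3)}.$$
By algebraic independence and unique factorisation, the linear form $l_1-l_3$ in $t$ would be proportional to $l_1-l_4$ or to $l_2-l_3$. Three of the points $e_a+e_b\in\mathbb R^6$ would then be collinear. This is impossible because they lie on a sphere. Hence at most three components of $w$ are nonzero.

Distinct components are orthogonal, since their frequencies lie on distinct lines. So the cubic sum contributes to the mean of $f(z+w)-f(z)$ through at most one term $-3w_{ab}w_{bc}w_{ac}$. For real $y,s$, the Taylor remainder of $y^2+y^4$ is
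$$s^2+6y^2s^2+4ys^3+s^4\ge s^2+s^4/3\ge|s|^3.$$
Since $|s_1|^3+|s_2|^3+|s_3|^3\ge3|s_1s_2s_3|$, the mean of $f(z+w)$ is at least $f(z)$.

Now put $\theta_a=t_ax_1+t_a^2x_2$ and $w_{ab}=\cos(\theta_a-\theta_b)$. This is a quasiperiodic solution of mean zero. The mean of $f(w)-f(0)$ equals
$$15\cdot\tfrac78-3\cdot20\cdot\tfrac14=-\tfrac{15}8.$$
Thus $u_n=w(n\,\cdot)$ violates (L). This proves (a).

### 6.2. Decomposing test fields

Let $p\ge2$, and realise a test field $W$ on its path space. Translations act strongly continuously on $L^p(\mathbf P)$. We identify $U\in L^p(\mathbf P)$ with the stationary field formed by its translates.

The spectral theorem defines $\mu(D)$ on $L^2(\mathbf P)$ for bounded Borel $\mu$. For $\mu\in C_c^\infty$ it is a convolution operator, bounded on $L^p$. The *spectrum* of $U$ is the support of its spectral measure. Fields with compact spectrum are smooth, with all derivatives in $L^p$.

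Let $\Pi(\xi)$ be the orthogonal projection onto $\ker\mathbb A(\xi)$. The equation $\mathcal AW=0$ gives $\Pi(D)W=W$. Ergodicity and $\mathbf EW(0)=0$ give $1_{\{0\}}(D)W=0$.

**Lemma 10.** *Let $\mathcal H$ be an arrangement, and let $U\in L^p(\mathbf P)$ satisfy $1_{\{0\}}(D)U=0$. Then $U$ is an $L^p$ limit of sums $\sum_{H\ne\{0\}}U_H$. Here each $U_H\in L^p$ is obtained from $U$ by a real even scalar multiplier and has compact spectrum in $H^\circ$.*

*Proof.* Let $\beta\in C_c^\infty(\mathbb R)$ be real and equal to $1$ near $0$, and let $L\to\infty$. The operators $\beta(L\operatorname{dist}(D,H))$ are averages along $H^\perp$. By the mean ergodic theorem they converge strongly in $L^p$ to $1_H(D)$. Also $\beta(|D|/L)\to I$ strongly. Hence the multipliers
$$1_H(\xi)\,\beta(|\xi|/L)\prod_{H'\in\mathcal H,\ H'\subsetneq H}\big(1-\beta(L\operatorname{dist}(\xi,H'))\big)$$
converge strongly in $L^p$ to $1_{H^\circ}(D)$. The sets $H^\circ$ partition $\mathbb R^d$. ∎

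### 6.3. Proof of (b)

Necessity follows by rescaling periodic solutions. For sufficiency, let $f$ be $\mathcal A$-quasiconvex. By Theorem 1 it suffices to prove (S). By continuity in $L^p$, we may replace $W$ by a sum $\sum U_H$ from Lemma 10.

The field $U_H$ depends only on the coordinates in $H$, and $\Pi$ is smooth on $H^\circ$. Choose a real even $\chi\in C_c^\infty(H^\circ)$ equal to $1$ on the spectrum of $U_H$. Let $k_H$ be the Schwartz kernel on $H$ with symbol $\chi\Pi$. Then $U_H=k_H*U_H$.

Let $U_H^L$ be the periodic extension of $U_H$ from $H\cap[0,L)^d$. Every realisation of
$$w^L=\sum_Hk_H*U_H^L$$
is a smooth $L\mathbb Z^d$-periodic solution of mean zero. For $x\in LQ$, Minkowski's inequality gives
$$\Big\|w^L(x)-\sum_HU_H(x)\Big\|_{L^p(\mathbf P)}\le2\sum_H\|U_H\|_p\int_{\{y\in H:\ |y|\ge\operatorname{dist}(x,\partial(LQ))\}}|k_H(y)|\,dy.$$
The $p$-th power of the right side, averaged over $LQ$, tends to zero. By stationarity,
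$$\mathbf Ef\Big(z+\sum_HU_H(0)\Big)=\lim_{L\to\infty}L^{-d}\,\mathbf E\int_{LQ}f(z+w^L)\ge f(z).\qquad∎$$

## 7. Proof of Theorem 4

**Necessity.** We recall the classical argument. Suppose $\sum c_i\xi_i=0$ with all $c_i\ne0$. Weak continuity forces the mean of $f(z+\sum s_i\lambda_i\cos(c_i\xi_i\cdot x))$ to equal $f(z)$. The coefficient of $s_1\cdots s_r$ in this mean is a positive multiple of $D^rf(z)[\lambda_1,\dots,\lambda_r]$, so it vanishes. For a general dependent tuple, apply this to a minimal dependent subtuple and differentiate in $z$.

**Sufficiency.** For $z\in\mathbb R^N$ and $2\le r\le\deg f$, define the continuous multilinear form
$$\Lambda(U_1,\dots,U_r)=\mathbf E\,D^rf(z)[U_1(0),\dots,U_r(0)]$$
on $L^p(\mathbf P)$. It suffices to prove $\Lambda(W,\dots,W)=0$ for every test field $W$.

Indeed, Taylor's formula then gives $\mathbf Ef(z+W(0))=f(z)$, so the functions $\max(L\pm f,0)$ satisfy (S). Applying Theorem 2 and letting $L\to\infty$ gives $\langle\nu_x,f\rangle=f(u(x))$ for the Young measures of (1). Since $p>\deg f$, this yields weak convergence in $L^1$.

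*Step 1: a criterion for vanishing.* A *sheet* is a nonzero linear subspace or, when $d=3$, the real zero set of a real homogeneous polynomial of degree at least two that is irreducible over $\mathbb C$. Sheets of the second kind are called *curved*, and their regular points are those where the gradient of the polynomial is nonzero.

A *piece* on a sheet $V$ is a field $U\in L^p(\mathbf P)$ with two properties:

* its spectrum $K$ is a compact set of nonzero regular points of $V$;
* $U=\pi(D)U$ for a matrix function $\pi\in C_c^\infty(\mathbb R^d)$ with $\mathbb A\pi=0$ on a neighbourhood of $K$ in $V$.

Let $U_i$ be pieces with data $V_i,K_i,\pi_i$. Put $\mathbf V=\prod V_i$, $\mathbf K=\prod K_i$ and $s=\xi_1+\dots+\xi_r$. The bounded function
$$F(x_1,\dots,x_r)=\mathbf E[U_1(x_1)\otimes\dots\otimes U_r(x_r)]$$
has Fourier transform supported in $\mathbf K$. By stationarity, $\widehat F$ is annihilated by the components of $s$. By the spectral theorem, it is also annihilated by every polynomial in $\xi_i$ that vanishes on $V_i$. Up to a constant factor,
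$$\Lambda(U_1,\dots,U_r)=\langle\widehat F,\Theta\rangle,\qquad\Theta(\xi)=D^rf(z)[\pi_1(\xi_1)\,\cdot\,,\dots,\pi_r(\xi_r)\,\cdot\,].$$
By Hadamard's lemma and a partition of unity, this pairing is zero provided that
$$\text{near each point of }\mathbf K,\quad\Theta|_{\mathbf V}=s\cdot G\ \text{ for some smooth }G.\tag{16}$$

By (MT), $\Theta$ vanishes at the linearly dependent tuples in $\mathbf V$ near $\mathbf K$. In particular it vanishes at those where $s=0$. Hence (16) holds wherever $s|_{\mathbf V}$ is a submersion, and it holds everywhere if all the $V_i$ are linear.

If $\mathcal A$ is adapted to an arrangement, the fields obtained from $W$ in Lemma 10 are pieces on linear sheets. This proves the theorem in that case. It includes $d\le2$, where the rank can drop only on finitely many lines.

*Step 2: decomposition when $d=3$.* For $r=2$, (MT) gives $\Pi(\xi)D^2f(z)\Pi(\xi)=0$ for $\xi\ne0$, so $\Lambda(W,W)=0$. For $r\ge4$ all tuples are dependent. Then $D^rf(z)$ vanishes on the span of the kernels $\ker\mathbb A(\xi)$, $\xi\ne0$, and $W$ takes its values in this span. It remains to treat $r=3$.

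Let $\rho$ be the generic rank of $\mathbb A$. We may assume $\rho\ge1$. There is a nonempty finite union $\Sigma$ of lines through the origin such that:

1. the restriction of $\Pi$ to $\{\operatorname{rank}\mathbb A=\rho\}$ extends to a smooth projection $\Pi_0$ on $\mathbb R^3\setminus\Sigma$;
2. outside $\Sigma$, the set $\{\operatorname{rank}\mathbb A<\rho\}$ is a finite union of two-dimensional sheets, which are regular and pairwise disjoint there, and on each of which the rank is constant.

For (1), take the Plücker vector of $\rho$ generically independent rows of $\mathbb A$ and divide it by the greatest common divisor of its entries. The resulting vector vanishes on only finitely many lines, and elsewhere it defines a smooth map into the Grassmannian. For (2), factor the greatest common divisor of the $\rho\times\rho$ minors and use Bézout's theorem. By continuity, $\mathbb A\Pi_0=0$.

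Apply Lemma 10 to $W$ and the lines of $\Sigma$. The terms on lines are pieces. The remaining term $U$ has compact spectrum outside $\Sigma$, so $\Pi_0(D)U$ is a piece on $\mathbb R^3$. The difference
$$U-\Pi_0(D)U=(\Pi-\Pi_0)(D)U$$
lies in $L^p$ and has spectrum on the sheets in (2). Smooth cutoffs split it into pieces, with $\pi$ a smooth extension of $\Pi|_V$ near the spectrum. Thus $W$ is an $L^p$ limit of finite sums of pieces.

*Step 3: curved sheets.* We prove $\Lambda(U_1,U_2,U_3)=0$ for all pieces, by induction on the number of indices $i$ for which $V_i$ is curved. Step 1 covers the case in which there are none.

Suppose $V_1$ is curved. Outside finitely many lines, each regular $\xi\in V_1$ has the following properties:

* it is not an inflection point of the corresponding projective curve;
* its tangent plane $T_\xi V_1$ contains none of the linear sheets among $V_2,V_3$;
* if $T_\xi V_1=T_\eta V_i$ at a regular point $\eta$ of a curved $V_i$, then $V_i=V_1$ and $\eta\in\mathbb R\xi$.

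These are classical facts about irreducible complex plane curves of degree at least two. Such a curve has finitely many inflection points. Its Gauss map is birational onto the dual curve, which is irreducible, is not a line, and determines the original curve.

Apply Lemma 10 to $U_1$ and the exceptional lines. The terms on lines are covered by the induction hypothesis. So we may assume that all points of $K_1$ have the three properties.

Consider a point of $\mathbf K$ at which $s|_{\mathbf V}$ is not a submersion. Then $T_{\xi_i}V_i\subset T_{\xi_1}V_1$ for $i=2,3$. Hence $V_1=V_2=V_3$ and the $\xi_i$ are parallel. Near this point, parametrise $\mathbf V$ by $\xi_i=r_i\gamma(y_i)$, where $r_i\ne0$, the $y_i$ are close to a common value, and $\det(\gamma,\gamma',\gamma'')\ne0$.

The function $\Theta$ vanishes whenever $y_i=y_j$ for some $i\neq j$. It is therefore a smooth multiple of $\prod_{i<j}(y_i-y_j)$. This product is in turn a smooth nonvanishing multiple of
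$$\det(\xi_1,\xi_2,\xi_3)=s\cdot(\xi_1\times\xi_2).$$
So (16) holds at this point too. This completes the induction and the proof. ∎

## References

[AE] N. Antonić, M. Erceg, *One-scale H-distributions and variants*, arXiv preprint (2022).

[AM] N. Antonić, D. Mitrović, *H-distributions: an extension of H-measures to an $L^p$–$L^q$ setting*, Abstr. Appl. Anal. (2011).

[CR] E. Curcă, B. Raiţă, *Comparison of polynomial matrix differential operators*, arXiv:2603.03747.

[D] B. Dacorogna, *Weak continuity and weak lower semicontinuity of nonlinear functionals*, Lecture Notes in Math. 922, Springer, 1982.

[FM] I. Fonseca, S. Müller, *$\mathcal A$-quasiconvexity, lower semicontinuity, and Young measures*, SIAM J. Math. Anal. 30 (1999), 1355–1390.

[G] P. Gérard, *Microlocal defect measures*, Comm. Partial Differential Equations 16 (1991).

[GR1] A. Guerra, B. Raiţă, *On the necessity of the constant rank condition for $L^p$ estimates*, arXiv:2007.00484.

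[GR2] A. Guerra, B. Raiţă, *Quasiconvexity, null Lagrangians, and Hardy space integrability under constant rank constraints*, arXiv:1909.03923.

[GV] R. Gundy, N. Varopoulos, *Les transformations de Riesz et les intégrales stochastiques*, C. R. Acad. Sci. Paris 289 (1979).

[HKL] T. Harris, B. Kirchheim, C.-C. Lin, *Two-by-two upper triangular matrices and Morrey's conjecture*, Calc. Var. Partial Differential Equations 57 (2018).

[HNR] M. Härkönen, L. Nicklasson, B. Raiţă, *Syzygies, constant rank, and beyond*, arXiv:2112.12663.

[KP] D. Kinderlehrer, P. Pedregal, *Gradient Young measures generated by sequences in Sobolev spaces*, J. Geom. Anal. 4 (1994).

[LMM] J. Lee, P. F. X. Müller, S. Müller, *Compensated compactness, separately convex functions and interpolatory estimates between Riesz transforms and Haar projections*, arXiv:0902.2102.

[Mu] F. Murat, *Compacité par compensation: condition nécessaire et suffisante de continuité faible sous une hypothèse de rang constant*, Ann. Scuola Norm. Sup. Pisa (4) 8 (1981), 69–102.

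[Mü] S. Müller, *Rank-one convexity implies quasiconvexity on diagonal matrices*, Int. Math. Res. Not. (1999).

[Š] V. Šverák, *Rank-one convexity does not imply quasiconvexity*, Proc. Roy. Soc. Edinburgh A 120 (1992).

[T1] L. Tartar, *Compensated compactness and applications to partial differential equations*, Heriot-Watt Symposium IV, Pitman, 1979.

[T2] L. Tartar, *H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations*, Proc. Roy. Soc. Edinburgh A 115 (1990).
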